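\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{subproof}[1][Proof]{\begin{proof}[#1]}{\end{proof}}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\df}{def}

\title{Tight minimum degree conditions for subcubic minors and subdivisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Seymour asked which graphs $H$ are minors of every graph with minimum degree at least $|V(H)|-1$.
We prove that every sufficiently large graph of maximum degree at most three has this property, and hence has it for subdivisions as well.
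Earlier positive answers for large graphs require small separators, whereas ours includes cubic expanders.
The degree bound is best possible for every $H$, and it gives the optimal bound on the chromatic and list-chromatic numbers of graphs with no subdivision of a given large subcubic graph.
We also exhibit a planar graph for which the subdivision property fails, settling a point raised by Liu and Yoo.
\end{abstract}

\section{Introduction}

All graphs in this paper are finite, simple and nonempty. A graph is \emph{subcubic} if its maximum degree is at most three. The following question is due to Seymour.

\begin{question}[\cite{seymour2016}]\label{q:chi}
Which graphs $H$ are minors of every graph with chromatic number at least $|V(H)|$?
\end{question}

Hadwiger conjectured that all graphs are, but a counterexample has recently been announced \cite{openai}. So the answer depends on $H$. A graph with chromatic number $t$ has a subgraph with minimum degree at least $t-1$, which leads to two stronger properties.

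\begin{question}[\cite{seymour2017}]\label{q:minor}
Which graphs $H$ are minors of every graph with minimum degree at least $|V(H)|-1$?
\end{question}

\begin{question}[\cite{liuyoo}]\label{q:subdiv}
Which graphs $H$ have a subdivision in every graph with minimum degree at least $|V(H)|-1$?
\end{question}

The complete graph on $|V(H)|-1$ vertices shows that no smaller degree can suffice. Trees, cycles, wheels \cite{turner} and some small planar graphs \cite{diwan} satisfy Question \ref{q:subdiv}. Liu and Yoo \cite{liuyoo} proved that a large class of apex-outerplanar graphs satisfies Question \ref{q:minor}. Norin and Turcotte \cite{norin} proved this for all sufficiently large bipartite graphs of bounded degree in a monotone class with strongly sublinear separators, and showed that none of these three hypotheses can be dropped in general.

All of these results concern graphs with small separators. So do the asymptotically sharp average degree theorems of Haslegrave, Kim and Liu \cite{hkl} and of Hendrey, Norin and Wood \cite{hnw}. For an arbitrary graph with $t$ vertices and $q$ edges, Reed and Wood \cite{reedwood} showed that average degree $t+6.291q$ forces a minor. This is about $10.44t$ for cubic graphs.

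Our main result answers all three questions for large subcubic graphs, with no assumption on separators or bipartiteness.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
There exists $t_0$ such that if $H$ is a subcubic graph on $t\ge t_0$ vertices, then every graph with minimum degree at least $t-1$ contains a subdivision of $H$.
\end{restatable}

Some lower bound on $t$ is needed, since the icosahedron has no $K_{3,3}$-minor. To our knowledge, Theorem \ref{thm:main} gives the first family of bounded-degree expanders satisfying Question \ref{q:minor}. It becomes false for maximum degree five (Section \ref{sec:conclusion}).

\subsection{Consequences}

Greedy coloring gives the analogues of the conjectures of Hadwiger and Haj\'os for large subcubic graphs.

\begin{corollary}
If $H$ is subcubic and has $t\ge t_0$ vertices, then every graph with no subdivision of $H$ is $(t-1)$-colorable, $(t-1)$-list-colorable and $(t-1)$-correspondence-colorable.
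\end{corollary}

A graph with $t$ vertices, $q$ edges and minimum degree at least three is a minor of a cubic graph on $2(q-t)\geq t$ vertices. Hence we also obtain a bound for denser graphs.

\begin{corollary}
If $H$ has $t\ge t_0$ vertices, $q$ edges and minimum degree at least three, then $H$ is a minor of every graph with minimum degree at least $2(q-t)-1$, and hence of every graph with average degree at least $4(q-t)$.
\end{corollary}

For cubic graphs the latter bound is $2t$.

\subsection{Paper outline}

For subcubic $H$, minors and subdivisions are equivalent, so we look for a minor. Deleting an independent set of about $t/4$ vertices, and a few edges, breaks $H$ into small pieces. The deleted vertices have about $3t/4$ edges to the pieces, that is, one for each remaining vertex. We use a variant of the well-connected sets of Liu and Yoo \cite{liuyoo} to embed the pieces so that every vertex of some region has a fan to all of them. Such a fan uses only $3t/4$ edges at its root, leaving $t/4$ neighbors spare. Linear programming duality turns this into room for the $t/4$ deleted vertices. The count is exactly tight, and much of the work lies in showing that there is room to spare unless the host graph contains a near-clique.

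This argument takes place in a reduced graph given by the regularity lemma. Section \ref{sec:placements} states the result we need there, and Section \ref{sec:reduced} proves it. In Section \ref{sec:main} we pass to the reduced graph, treat near-cliques and prove Theorem \ref{thm:main}. Section \ref{sec:conclusion} contains two counterexamples and an open question.

\section{Placements}\label{sec:placements}

For a vertex set $A$, let $N(A)$ be the set of vertices outside $A$ with a neighbor in $A$. A vertex counts as a non-neighbor of itself. A set is \emph{connected} if it induces a connected subgraph. Two possibly overlapping sets are \emph{joined} if some edge has one end in the first and its other end in the second. Throughout,
\[
K=1100,\qquad \nu=(10^6K)^{-3},\qquad \nu\gg\xi\gg\gamma\gg\beta\gg\eta>0,
\]
where each of $\xi,\gamma,\beta,\eta$ is sufficiently small in terms of the previous constant.

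A \emph{placement} of $H$ in a graph $R$ assigns to each vertex of $H$ a connected set of $R$, so that adjacent vertices receive joined sets. A subcubic graph on $t$ vertices is \emph{admissible} if at most three of its vertices have degree less than three, and either no component is $K_4$ or all but at most $\sqrt t$ vertices lie in $K_4$ components.

\begin{theorem}\label{thm:reduced}
Let $D$ be a sufficiently large integer. Let $R$ be a graph whose vertex set is the disjoint union of $V_0$ and $X$, and let $V_0\supseteq V_1\supseteq\dots\supseteq V_{80}\neq\emptyset$. Suppose that $|X|\le2\xi D$, that $|V_0\setminus V_{80}|\le\eta|V_{80}|$, and that for $0\le j<80$ every vertex of $V_{j+1}$ has at least $D$ neighbors in $V_j\cup X$. If $H$ is admissible and $t=|V(H)|$ is sufficiently large in terms of $|V(R)|$, then either
\begin{enumerate}[label=(\alph*)]
\item $H$ has a placement in which each vertex of $R$ lies in at most $t/((1+\eta/2)D)$ sets, or
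\item there is $U\subseteq V_1\cup X$ with $(1-\beta)D\le|U|\le(1+\beta)D$ such that all but at most $\gamma D$ vertices of $U\setminus X$ have at most $\gamma D$ neighbors outside $U$.
\end{enumerate}
\end{theorem}

We keep this setting until the end of Section \ref{sec:reduced}. Asymptotic notation refers to $t\to\infty$ with $R$ and $D$ fixed.

\subsection{Pieces and centers}

Given an independent set $Z$, we call its vertices \emph{centers} and the components of the remaining graph \emph{pieces}. A center is \emph{split} if it has degree three and its neighbors are not all in one piece. The next lemma uses known ideas on non-separating independent sets \cite{speck} and fragmentability \cite{edwards}.

\begin{lemma}\label{lem:decomp}
There are $\zeta\in\{6/25,1/4\}$, a subdivision $H'$ of $H$ with $t+o(t)$ vertices, and an independent set $Z$ of $H'$ of size $(\zeta+o(1))t$, such that every piece is $3$-colorable and has $O(\sqrt t)$ vertices. Moreover, if no component of $H$ is $K_4$ and $\zeta=1/4$, then at least $t/100$ centers are split.
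\end{lemma}

\begin{proof}
In a component with $n$ vertices, take a maximal independent set $I$ of vertices of degree three whose deletion leaves the component connected. Then $n-|I|-1\le 3n/2-3|I|$, so $|I|\le n/4+1/2$. No remaining block has a vertex of degree three within that block, since it could be added to $I$. So what remains is a cactus. If $|I|>n/4$, remove one vertex from $I$.

Let $Z$ be the union of these sets. Then $|Z|\le t/4$, and $H\setminus Z$ has no $K_4$ subgraph and has treewidth at most three. Hence deleting $O(\sqrt t)$ edges of $H\setminus Z$ leaves components with at most $\sqrt t$ vertices. Subdivide these edges and add the new vertices to $Z$.

Every independent set of a subcubic graph extends to one containing at least a quarter of the vertices, and split centers stay split under such an extension. If $H$ has a $K_4$ component or at least $t/100$ centers are split, extend $Z$ to size $(1/4+o(1))t$. Otherwise, first remove from $Z$ all centers of degree three that are not split, which enlarges pieces by a factor of at most four. Then extend $Z$ to size $(6/25+o(1))t$. The pieces are $3$-colorable by Brooks' theorem.
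\end{proof}

Fix such $\zeta$, $H'$ and $Z$. Give each vertex of $H'$ the \emph{mass} $(1+\eta)D/|V(H')|$. The \emph{load} on a vertex of $R$ is the mass of the vertices whose sets contain it. A placement of $H'$ is \emph{good} if all loads are at most $1+o(1)$. A good placement gives outcome (a). We list three neighbors for each center, with repetitions for the $o(t)$ centers of smaller degree; an isolated vertex can be placed anywhere.

Our random placements are determined by independent choices, one for each piece and one for each center. The choice for a piece affects only that piece and the centers adjacent to it. By the bounded differences inequality, loads and similar masses are within $o(1)$ of their expectations with probability $1-o(1)$. So it suffices to estimate expectations, and we suppress factors $1+o(1)$ when doing so.

A \emph{price} is a nonnegative function $w$ on vertices, extended additively to sets. The price of a placement is the sum over $v$ of $w(v)$ times the load on $v$. We will consider finitely many \emph{rules} for completing a random placement. Suppose that for every $w$ some rule has expected price at most $\lambda w(V(R))$. Then, by the minimax theorem, some distribution on rules gives expected load at most $\lambda$ on every vertex. We sample from it independently for each piece or center to be placed.

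\subsection{Frames and supplies}

A \emph{frame} is a triple of pairwise joined connected sets. To place a piece on a frame, we assign its three color classes to the three sets by a uniformly random bijection.

Let $\cS$ be a family of disjoint vertex sets; we identify a vertex with its singleton. A \emph{supply} for $\cS$ is a collection of frames with nonnegative weights, in which each set of each frame is labeled by a member of $\cS$ that it contains, such that
\begin{itemize}
\item the sets with any given label have total weight exactly $1$, and
\item the sets containing any given vertex have total weight at most $1$.
\end{itemize}
If each piece is placed on a frame chosen with probability proportional to its weight, then each of its vertices receives a uniformly distributed label. Pieces of total mass at most $|\cS|$ then produce expected loads at most $1$. For an edge $xy$, the \emph{edge frame} $(\{x,y\},\{x,y\},\{x,y\})$ with weight $1/3$ is a supply for $x$, or for $\{x,y\}$.

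\begin{lemma}\label{lem:supply}
Let $S$ be a nonempty set of vertices in a graph $R'$, each of degree at least $0.99|S|$. Then the vertices of $S$ have a supply in $R'$.
\end{lemma}

\begin{proof}
Consider the frames in which each set contains exactly one vertex of $S$, its label. They exist, since $S$ either sends out an edge or contains a triangle. Given a price $w$, let $\mu$ be the least total price of the three sets of such a frame, and let $W=w(V(R'))/|S|$. By the minimax theorem it suffices to show $W\ge\mu/3$. Indeed, we then get frames of total weight $|S|/3$ covering each vertex at most once, and hence each vertex of $S$ exactly once.

Subtracting a constant from the prices on $S$, we may assume that some $s\in S$ has price $0$. Let $s$ have $i|S|$ neighbors in $S$ and $x|S|$ outside $S$. The frame $(\{s\},\{s,o\},\{s,o\})$ shows that each neighbor $o\notin S$ of $s$ has price at least $\mu/2$. So we are done unless the cheapest neighbor $s'\in S$ of $s$ exists and has price $b<0.34\mu$.

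Frames of the forms $(\{s'\},\{s\},\{s,o\})$, $(\{s\},\{s'\},\{s',o\})$ and $(\{s\},\{s'\},\{s''\})$ give three lower bounds. Neighbors of $s$ outside $S$ cost at least $\mu-b$, neighbors of $s'$ outside $S$ cost at least $\mu-2b$, and common neighbors in $S$ cost at least $\mu-b$. At least $(i-0.01)|S|$ neighbors of $s'$ are of the last two kinds. Thus
\[
W\ge ib+x(\mu-b)\qquad\text{and}\qquad W\ge ib+(i-0.01)(\mu-2b).
\]
If $x\ge0.51$, the first bound exceeds $\mu/3$. Otherwise their sum gives $2W\ge0.98\mu-xb\ge0.8\mu$.
\end{proof}

\section{Proof of Theorem \ref{thm:reduced}}\label{sec:reduced}

We first find either a large well-connected set or a bounded region with a small boundary.

\begin{lemma}\label{lem:region}
One of the following holds.
\begin{enumerate}[label=(\roman*)]
\item There is $L\subseteq V_1$ with $|L|\ge1000D$ such that no two vertices of $L$ are separated in $R$ by fewer than $0.35D$ other vertices.
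\item There are disjoint sets $\emptyset\ne C_0\subseteq V_1$ and $S_0\subseteq V_1\cup X$ with $|C_0\cup S_0|\le KD$ and $|S_0|\le0.71D$, such that every vertex of $C_0$ has at least $D$ neighbors in $C_0\cup S_0$, and some matching from $S_0$ to $V(R)\setminus(C_0\cup S_0)$ covers all but at most $0.011D$ vertices of $S_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the single part $V_0$. While some part $P$ contains two vertices of $V_{80}$ separated in $R$ by a set $Y$ with $|Y|<0.35D$, replace $P$ by its intersections with the two sides of $R\setminus Y$. Each step increases $\sum_P|N(P)\setminus X|$ by at most $2|Y|$. If we end with $p$ parts, then this sum is at most $0.7Dp$, and at most $0.35Dp$ vertices of $V_0$ lie in no part.

If (i) fails, then $|V_{80}|\le1001Dp$, so $|V_0\setminus V_{80}|\le1001\eta Dp$. Hence some part $P$ has $|N(P)\setminus X|+|P\setminus V_{80}|\le0.701D$. Put $C=P\cap V_{80}$ and $S=N(C)\cap(V_{79}\cup X)$. Then $0<|C|<1000D$ and $|S|\le0.71D$.

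Suppose that $S\subseteq V_j\cup X$ and that every matching from $S\setminus X$ to $V(R)\setminus(C\cup S)$ misses more than $D/100$ vertices of $S\setminus X$. By Hall's theorem, some $S'\subseteq S\setminus X$ has fewer than $|S'|-D/100$ neighbors outside $C\cup S$. Move $S'$ to $C$, and add to $S$ those of these neighbors that lie in $V_{j-1}\cup X$. Every vertex of $C$ still has $D$ neighbors in $C\cup S$, and $|S|$ drops by more than $D/100$. After at most $71$ such steps we obtain (ii).
\end{proof}

\subsection{Large well-connected sets}

\begin{lemma}\label{lem:large}
If Lemma \ref{lem:region}(i) holds, then $H'$ has a good placement.
\end{lemma}

\begin{proof}
Give each piece an independent uniformly random \emph{root} in $L$. A rule specifies a neighbor $u$ of each $v\in L$; a piece with root $v$ is placed on $(\{v\},\{v,u\},\{v,u\})$. It also specifies, for all $v_1,v_2,v_3\in L$, a connected set $B$ of at least two vertices containing them; a center whose neighbors have these roots is placed on $B$. The roots themselves contribute expected load less than $0.01$ to each vertex, and we leave this contribution out of the prices.

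Fix a price $w$. Let $W=w(V(R))/D$, and let $p(v)\le W$ be the least price of a neighbor of $v\in L$. Given \emph{terminals} $v_1,v_2,v_3\in L$, let $\bar p$ and $p^*$ be the mean and the maximum of the three numbers $p(v_i)$. We will find a set $B$ whose non-terminals have total price $\tau$ with
\begin{equation}\label{eq:tripod}
\tau/4+0.51\bar p\le0.98W.
\end{equation}
Since $\zeta\le1/4$ and $\frac23(1-\zeta)\le0.51$, the resulting rule has expected price at most $0.99w(V(R))$, which proves the lemma.

If the terminals are all equal, add a cheapest neighbor. Otherwise obtain $w'$ from $w$ by subtracting $p(v_i)/3$ on $N(v_i)$ for each $i$, and then setting the prices of the terminals to zero. Then $w'\ge0$ and $w'(V(R))\le D(W-\bar p)$. Let $\tau'$ be the least $w'$-price of a connected set containing the terminals. The following is a three-terminal case of the moat argument for Steiner trees \cite{akr}.

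\begin{claim}
$w'(V(R))\ge0.35D\cdot\frac34\tau'$.
\end{claim}

\begin{subproof}
Assume $\tau'>0$. Let $d_i(u)$ be the least $w'$-price of a path from $v_i$ to $u$, not counting $u$. We may assume that $a=d_1(v_2)$ is the smallest of the three distances between terminals. Let $b=\min\{d_3(v_1),d_3(v_2)\}$, so that $\tau'\le a+b$. Put $r_1=r_2=\theta a/2$ and $r_3=\theta(b-a/2)$, where $\theta=\min\{1,\tau'/(b+a/2)\}$. Then $\frac34\tau'\le\sum r_i\le\tau'$, and $r_i+r_j\le d_i(v_j)$ for $i\ne j$.

For $0<r\le r_i$, the vertices $u$ with $d_i(u)<r\le d_i(u)+w'(u)$ separate $v_i$ from another terminal, so there are at least $0.35D$ of them. Integrating over $r$ gives $\sum_u\ell_i(u)\ge0.35Dr_i$, where $\ell_i(u)=\min\{w'(u),\max\{r_i-d_i(u),0\}\}$. It remains to check that $\sum_i\ell_i(u)\le w'(u)$. If exactly two terms are positive, this follows from $r_i+r_j\le d_i(u)+d_j(u)+w'(u)$. If all three are, it follows from $\sum r_i\le\tau'\le\sum d_i(u)+w'(u)$.
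\end{subproof}

Let $B$ be an inclusion-minimal set attaining $\tau'$. Every leaf of every spanning tree of $R[B]$ is a terminal. Suppose that some terminal has at least two non-terminal neighbors in $B$. A spanning tree containing all edges at this terminal is then a path between the other two terminals. Each of those has only one neighbor in $B$, as otherwise its neighbor on the path could be deleted. So in all cases the terminals have at most $2,1,1$ non-terminal neighbors in $B$, in some order. Hence $\tau\le\tau'+\bar p+p^*/3$. Using $p^*/3\le\bar p$ and $p^*\le W$,
\[
\frac\tau4+0.51\bar p\le\frac{W-\bar p}{1.05}+0.76\bar p+\frac{p^*}{12}\le0.953W+0.02p^*\le0.98W.
\]
This proves \eqref{eq:tripod}.
\end{proof}

\subsection{Finding a core}

From now on, let $C_0$ and $S_0$ be as in Lemma \ref{lem:region}(ii). A \emph{core} is a pair $(M,U)$ with $M\subseteq U\cap C_0$ and $U\subseteq C_0\cup S_0$ such that $|U|\le(1+\beta)D$, $|M|\ge(\zeta-\beta)D$, and every vertex of $M$ has at least $(1-\beta)D$ neighbors in $U$. We show that either there is a good placement or there is a core.

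Let $s_0=\lceil(1-\zeta)(1+\eta)D\rceil$. A \emph{state} consists of a nonempty set $C\subseteq C_0$ and a family $\cS$ of disjoint subsets of $(C_0\cup S_0)\setminus C$, called \emph{ports}, satisfying the following.
\begin{itemize}
\item Each port is a vertex or an edge. In the latter case one end, called the \emph{tail}, has an independent neighborhood in $C$.
\item Let $\Gamma$ be obtained from $R[C\cup\bigcup\cS]$ by contracting each port to a vertex. Then every vertex of $C$ has degree at least $D$ in $\Gamma$.
\item Some single-vertex ports are declared \emph{raw}. The other ports have a supply whose sets avoid $C$ and the raw ports.
\item $|\cS|$ plus twice the number of raw ports is at most $s_0+2$.
\end{itemize}
Taking $C_0$ and the vertices of $S_0$ gives a state: matched vertices are supplied by edge frames, and the others are raw. The next proof adapts the contraction argument of Liu and Yoo \cite{liuyoo}.

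\begin{lemma}\label{lem:state}
There is a state with no raw port and $|\cS|\ge s_0$ in which every $z\in C$ has a \emph{fan}, that is, paths in $\Gamma$ from $z$ to all the ports that pairwise share only $z$.
\end{lemma}

\begin{proof}
Choose a state with $|C|$ minimum and, subject to this, $|\cS|$ minimum.

\begin{claim}\label{cl:wc}
Every nonempty $A\subseteq C$ has $|N_\Gamma(A)|\ge|\cS|$.
\end{claim}

\begin{subproof}
Choose $A$ with $|N_\Gamma(A)|$ minimum and suppose that $|N_\Gamma(A)|<|\cS|$. There are $|N_\Gamma(A)|$ disjoint paths in $\Gamma\setminus A$ from $N_\Gamma(A)$ to $\cS$, each meeting $\cS$ only in its last vertex. Otherwise a smaller set $Y$ meets all such paths, and the vertices reachable from $A$ in $\Gamma\setminus Y$ form a subset of $C$ with neighborhood in $Y$.

We remove from the supply the labels at which no path ends. Let $(B_1,B_2,B_3)$ be a frame of weight $\omega$. If only the label of $B_3$ is removed, replace the frame by $(B_1,B_2,B_1\cup B_3)$ and $(B_1,B_2,B_2\cup B_3)$, each of weight $\omega/3$. If only the label of $B_1$ is kept, replace it by $(B_1,B_1\cup B_2,B_1\cup B_2)$ with weight $\omega/3$. In both cases a union takes the label of its first member. If no label is kept, discard the frame. The result is a supply for the kept labels.

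Now extend every set along the path ending at its label, and relabel it by the first vertex of that path. The first vertex of a path ending at a raw port is declared raw. This gives a state with $A$ in place of $C$ and the smaller family $N_\Gamma(A)$ of ports, a contradiction.
\end{subproof}

Note that $|C|\ge D-|\cS|>2$. Suppose that $x$ is a raw port. By Claim \ref{cl:wc} with $A=C$, it has a neighbor in $C$. If two of its neighbors $y,z\in C$ are adjacent, make them ports and supply $x,y,z$ by the frame $(\{x\},\{y\},\{z\})$ of weight $1$. Otherwise take any neighbor $y\in C$, and replace $x$ by the port $\{x,y\}$ with tail $x$, supplied by its edge frame. No vertex of $C$ is adjacent to both $x$ and $y$, so no degree drops. In both cases we obtain a state with smaller $C$, a contradiction.

Similarly $|\cS|\ge s_0$, since otherwise we could turn a vertex of $C$ into a raw port. The fans exist by Claim \ref{cl:wc} and Menger's theorem.
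\end{proof}

\begin{lemma}\label{lem:fans}
If no component of $H$ is $K_4$, then there is a good placement or a core.
\end{lemma}

\begin{proof}
Take the state given by Lemma \ref{lem:state}, let $s=|\cS|$, and place the pieces using its supply. This leaves $C$ untouched. A rule assigns to each triple of ports a connected subset of $C$ joined to all three; it is used for the centers whose neighbors have these labels. The centers have mass $n=\zeta(1+\eta)D$. With $\rho=3\zeta/(1-\zeta)$ we have $3n\le\rho s$ and $n\le D-s+2\eta D$.

Assume that there is no good placement. Then there is a price $w$ on $C$ for which every rule has expected price more than $W=w(C)$.

Let $z$ be a cheapest vertex of $C$ and let $(P_x)_{x\in\cS}$ be a fan from $z$. By taking shortcuts, we may assume that the only neighbor of $z$ on each path is its second vertex. Let $F$ be the total price of the interiors of these paths, and let $T$ be the set of vertices of $C$ in none of the interiors. Then $W=F+w(T)$, and $T$ contains at least $D-s$ neighbors of $z$.

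Our first rule assigns to $(x_1,x_2,x_3)$ the vertex $z$ together with the interiors of the three paths $P_{x_i}$. Labels are uniform, so its expected price is at most $nw(z)+\rho F$. Hence $w(z)>0$, and we scale so that $w(z)=1$. We obtain
\begin{equation}\label{eq:tight}
D-s\le|T|\le w(T)<D-s+2\eta D-(1-\rho)F.
\end{equation}

\begin{claim}
There are $U'\subseteq V(\Gamma)$ and $M'\subseteq U'\cap C$ with $|U'|\le(1+42\eta)D$ and $|M'|\ge(\zeta-3\sqrt\eta)D$, such that every vertex of $M'$ has at least $(1-3\sqrt\eta)D$ neighbors in $U'$.
\end{claim}

\begin{subproof}
If $\zeta=6/25$, then $1-\rho>1/20$. So \eqref{eq:tight} gives $F\le40\eta D$ and $|V(\Gamma)|\le|T|+F+s\le(1+42\eta)D$. We take $U'=V(\Gamma)$ and $M'=C$.

Now let $\zeta=1/4$. Let $U'$ consist of $T$ and the second vertices of the paths, and let $M'=\{v\in T:w(v)\le1+\sqrt\eta\}$. The bounds on their sizes follow from \eqref{eq:tight}. Fix $z'\in M'$ and let $j$ be its number of neighbors outside $U'$. It suffices to show that $j\le3\sqrt\eta D$.

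For a port $x$, let $d(x)$ be the least price of the interior of a path from $z'$ to $x$ through $C$. Let $g(x)$ be the price of the interior of $P_x$ minus $d(x)$. Some fan from $z'$ avoids $D-s$ of its neighbors in $C$, so $\sum_x d(x)\le W-(D-s)\le F+2\eta D$. Thus $\sum_xg(x)\ge-2\eta D$. If $z'$ has $k\geq1$ neighbors on $P_x$ after the second vertex, then jumping to the last of them skips at least $k$ interior vertices, so $g(x)\ge k$. Writing $y^+=\max\{y,0\}$, we get $\sum_xg(x)^+\ge j$.

Our second rule uses, for each triple, the cheaper of the set from the first rule and the analogous set formed from $z'$ and its cheapest paths. Compared with our estimate for the first rule, this saves at least $(g(x_1)+g(x_2)+g(x_3)-\sqrt\eta)^+$ per unit of mass. At a split center, one of the three labels is independent of the other two. By Jensen's inequality, the expected saving there is at least $j/s-\sqrt\eta-4\eta D/s\ge j/D-2\sqrt\eta$. The split centers have mass at least $D/100$, and $n+F\le W+2\eta D$. As the second rule also costs more than $W$, we have $(j-2\sqrt\eta D)/100\le2\eta D$, as required.
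\end{subproof}

Each vertex of $M'$ has at most $4\sqrt\eta D$ non-neighbors in $U'$. A tail has an independent neighborhood in $M'$, so it has at most $4\sqrt\eta D$ neighbors there. Hence at most $4\eta^{1/4}D$ vertices of $M'$ are adjacent to more than $\eta^{1/4}D$ tails. Delete these from $M'$, and replace each two-vertex port in $U'$ by its end other than the tail. This gives a core.
\end{proof}

\begin{lemma}\label{lem:K4}
If all but $\sqrt t$ vertices of $H$ lie in $K_4$ components, then there is a good placement or a core.
\end{lemma}

\begin{proof}
The other components have mass $o(1)$ and can be placed on any edge. We can place $K_4$ on an edge as $\{a\},\{b\},\{a,b\},\{a,b\}$ and on a triangle as $\{a\},\{b\},\{c\},\{a,b\}$. By symmetrizing, cliques with $2,3,4,5$ vertices can carry $K_4$ components of total mass $4/3,12/5,4,5$, respectively.

Start with $A=C_0$. To \emph{process} a vertex with a neighbor in $A$, extend it by vertices of $A$ to a clique that either has four vertices or is \emph{small}, meaning that it has fewer and has no common neighbor in $A$. Then delete the clique from $A$. First process in turn each unmatched vertex of $S_0$ that still has a neighbor in $A$. Let $M$ be the set $A$ after this; then $|M|\ge0.29D-0.033D>D/4$. Next process vertices of $A$ until $A$ is independent or $|A|\le4$.

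Let $U$ consist of the matched vertices of $S_0$ and the chosen cliques. Let $q$ be the number of matched vertices of $S_0$ plus the number of small cliques. The final set $A$ is nonempty. Each of its vertices has at least $D-3$ neighbors in $U$ and misses a vertex of every small clique. So the cliques and the matching edges carry mass at least $D-3+q/3$. We may assume that they carry less than $(1+\eta)D$, so that $q\le4\eta D$ and $|U|\le(1+13\eta)D$.

Each vertex of $A$ is now complete to all but $14\eta D$ of the chosen $4$-cliques. If $|A|\ge2\eta D$, we extend $\lceil2\eta D\rceil$ of them to disjoint $5$-cliques and obtain a good placement. Otherwise $(M,U\cup A)$ is a core, because all neighbors of $M$ in $C_0\cup S_0$ lie in $U\cup A$.
\end{proof}

\subsection{Using a core}

By Lemmas \ref{lem:region}--\ref{lem:K4}, the following lemma completes the proof of Theorem \ref{thm:reduced}.

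\begin{lemma}\label{lem:core}
If $(M,U)$ is a core, then there is a good placement or $U$ satisfies Theorem \ref{thm:reduced}(b).
\end{lemma}

\begin{proof}
We may assume that $|M|=\lceil(\zeta-\beta)D\rceil$. Let $E$ be the set of vertices of $U$ with more than $\sqrt\beta D$ non-neighbors in $M$. Each vertex of $M$ has at most $2\beta D$ non-neighbors in $U$, so $|E|\le\sqrt\beta D$.

\begin{claim}\label{cl:complete}
Let $M'\subseteq M$. Suppose that vertices of total mass at least $(1+5\sqrt\beta)D-|M'|$ have been placed outside $M'$ with loads at most $1+o(1)$. Suppose also that the set of every placed vertex with an unplaced neighbor meets $U\setminus E$. Then there is a good placement.
\end{claim}

\begin{subproof}
Place the other vertices one at a time on single vertices of $M'\setminus E$. At each step, all but $3\sqrt\beta D$ of these are joined to the sets of the placed neighbors. Fewer than $|M'\setminus E|-3\sqrt\beta D$ have load at least $1$, so there is always a choice with load less than $1$.
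\end{subproof}

\begin{claim}\label{cl:rest}
If $J$ is a set of at most $D/200$ vertices containing $X$, then the vertices of $U\setminus(M\cup J)$ have a supply in $R\setminus(M\cup J)$.
\end{claim}

\begin{subproof}
Their degrees there are at least $D-|M|-D/200\ge0.99|U\setminus M|$, so Lemma \ref{lem:supply} applies.
\end{subproof}

Let $T=(U\cap C_0)\setminus(M\cup E)$ and $O=(C_0\cup S_0)\setminus U$. Since $|S_0|\le0.71D$, we have $|T|\ge0.03D$. Each vertex of $T$ has at least $D$ neighbors in $U\cup O$.

\medskip\noindent\textbf{Case 1:} At least half of the vertices of $T$ have at least $D/100$ neighbors in $O$.

Let $T_1$ consist of $\lceil D/1000\rceil$ of them. As $|O|\le KD$, at least $D/200$ vertices of $O$ have at least $|T_1|/(200K)$ neighbors in $T_1$. Let $Y$ consist of $\lceil\nu D\rceil$ of these, and match $T_1$ greedily into $O\setminus Y$. Supply $T_1$ by the edge frames of this matching. Apply Claim \ref{cl:rest} with $J$ consisting of $E$, $X$, $Y$ and the ends of the matching.

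Together this gives a supply with $\ell$ labels, where $(1-\zeta-3\xi)D\le\ell\le D$. Place each piece on it independently with probability $\min\{1,\ell/((1-\zeta)(1+\eta)D)\}$. For $y\in Y$, a given piece lands on an edge frame whose label is adjacent to $y$ with probability at least $1/(2\cdot10^5K)$. So a given center has all its neighbors on such frames with probability at least $125\nu$, whether or not they lie in the same piece.

Thus, for each $y\in Y$, centers of mass more than $2|Y|$ could be placed on $\{y\}$. Greedily place mass $1$ on each $y\in Y$. The total mass placed is at least $(1-\zeta-3\xi+\nu)D-o(1)$, and Claim \ref{cl:complete} applies with $M'=M$.

\medskip\noindent\textbf{Case 2:} At least half of the vertices of $T$ have at least $0.99D$ neighbors in $U$.

We may assume that $U$ does not satisfy (b). Then there is a matching of $\lceil\gamma D/2\rceil$ edges $so$ with $s\in U\setminus(E\cup X)$ and $o\notin U$. Let $M'$ consist of the unmatched vertices of $M$. Let $Y$ consist of $\lceil\nu D\rceil$ unmatched vertices of $T$ with at least $0.99D$ neighbors in $U$.

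We use \emph{special} vertices of $H'$, which have degree three and are pairwise at distance at least four. To each matching edge $so$, allot special vertices of mass $1/3$. Place each of them on $\{o\}$ and its three neighbors on $\{s\},\{s,o\},\{s,o\}$. This places mass $4/3$ with load $1$ on each of $s$ and $o$. Also place special vertices of mass $1$ on each vertex of $(U\cap X)\setminus E$. The special vertices needed have total mass at most $3\xi D$, so they can be chosen greedily. The set $B$ of vertices within distance two of them has mass at most $30\xi D$.

Apply Claim \ref{cl:rest} with $J$ consisting of $E$, $X$, $Y$ and the ends of the matching. Its set $S$ of labels satisfies
\[
(1-\zeta-2\nu)D\le|S|\le(1-\zeta+2\beta-\nu)D.
\]
This is less than the mass of $H'\setminus(Z\cup B)$. So we can place the pieces, with $B$ deleted, independently on this supply with a probability that gives each label expected mass exactly $1$.

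Each $y\in Y$ has at most $0.011D$ non-neighbors in $U$. Hence all of $H'\setminus Z$, except for mass $0.012D$, receives a label adjacent to $y$. It follows that centers outside $B$ of mass at least $D/5$ could be placed on $\{y\}$. Greedily place mass $1$ on each $y\in Y$.

We have now placed mass $1$ for each vertex of $U\setminus(E\cup M')$, and a further $1/3$ for each matching edge. The total is at least $(1-\beta-\sqrt\beta+\gamma/6)D-|M'|-o(1)$, so Claim \ref{cl:complete} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In the next two subsections, $H$ is an admissible graph on $t$ vertices, $t$ is large, and $G$ has minimum degree at least $t-1$. Let $C\subseteq V(G)$ be an inclusion-minimal nonempty set with $|N(C)|\le\xi t$, and let $X=N(C)$. Then
\begin{equation}\label{eq:conn}
\text{no set of at most $\xi t/2$ other vertices separates two vertices of $C$ in $G[C\cup X]$.}
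\end{equation}
Indeed, one side of such a separation would contain at most half of $X$, and its intersection with $C$ would contradict the minimality of $C$.

\subsection{Passing to a small subgraph}

The following proof uses the separator algorithm of Plotkin, Rao and Smith \cite{prs}.

\begin{lemma}\label{lem:local}
For every $\theta>0$ there is $K'$ with the following property. If $G$ has no $H$-minor, then there are nonempty sets $C\supseteq F_0\supseteq\dots\supseteq F_{80}$ with $|F_0|\le K't$ and $|F_{80}|\ge(1-\theta)|F_0|$, such that every vertex of $F_{j+1}$ has at least $(1-\theta)t$ neighbors in $F_j\cup X$.
\end{lemma}

\begin{proof}
Let $0<\epsilon\ll\theta$. For $F\subseteq C$, put
\[
\df(F)=\frac1t\sum_{v\in F}\bigl(t-1-|N(v)\cap(F\cup X)|\bigr)^+ .
\]
Let $a(x)=\epsilon(1+\min\{1,x^{-1/4}\})$. As $\df(C)=0$, there is a minimal nonempty $F\subseteq C$ with $\df(F)\le a(|F|/t)|F|$. Write $|F|=n=xt$.

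\begin{claim}
$x$ is bounded in terms of $\epsilon$.
\end{claim}

\begin{subproof}
Suppose that $x$ is large, and let $\delta=x^{-1/3}$. We maintain a partition of $F$ into sets $A,Y,B$ and the branch sets of a minor of an induced subgraph of $H$. Each branch set has at most $x^{2/3}$ vertices, and $|Y|+e(A,B)/t\le\delta|A|$, where $e(A,B)$ counts edges between $A$ and $B$. Initially $B=F$. While $|B|>0.7n$, perform the first applicable step.
\begin{enumerate}
\item If a nonempty $P\subseteq B$ has $|P|\le|B|/2$ and $|N(P)\cap B|\le\delta|P|$, move $P$ to $A$ and $N(P)\cap B$ to $Y$.
\item If a vertex of $B$ has at most $\delta t$ neighbors in $B$, move it to $A$.
\item If a branch set has no neighbor in $B$, move it to $A$.
\item Otherwise balls in $G[B]$ have more than $\delta t$ vertices at radius one, and grow by a factor $1+\delta$ until they exceed $|B|/2$. So $G[B]$ has diameter $O(x^{1/3}\log x)$. Some vertex of $H$ has no branch set. Give it one inside $B$, adjacent to the at most three existing branch sets of its neighbors, by taking a union of two shortest paths.
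\end{enumerate}
The process ends with $0.3n\le|B|\le0.7n$, and the branch sets have at most $\delta n$ vertices in total. So $F'=F\setminus A$ and $F''=F\setminus B$ cover $F$, each has at most $0.8n$ vertices, and $\df(F')+\df(F'')\le\df(F)+4\delta n$. The minimality of $F$ gives $a(0.8x)\le a(x)+4x^{-1/3}$, which is false for large $x$.
\end{subproof}

Let $F_0=F$, and let $F_{j+1}$ consist of the vertices of $F_j$ with at least $(1-(j+1)\theta/80)t$ neighbors in $F_j\cup X$. Since $\df(F)\le2\epsilon|F|$, we have $|F_0\setminus F_1|\le200\epsilon|F|/\theta$. For $j\ge1$, each vertex of $F_j\setminus F_{j+1}$ has at least $\theta t/80$ neighbors in $F_{j-1}\setminus F_j$, and each of those has fewer than $t$ neighbors in $F_{j-1}$. So $|F_j\setminus F_{j+1}|\le(80/\theta)|F_{j-1}\setminus F_j|$, and the lemma follows because $\epsilon\ll\theta$.
\end{proof}

\subsection{Near-cliques}

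We use Mader's theorem \cite{mader} that average degree at least $4k$ forces a $k$-connected subgraph, and the theorem of Thomas and Wollan \cite{tw} that $10k$-connected graphs are $k$-linked.

\begin{lemma}\label{lem:near}
Let $U\subseteq C\cup X$ with $|U|\ge(1-100\gamma)t$, and let $Q=U\cap C$. Suppose that each vertex of $Q$ has at most $t/20$ non-neighbors in $U$, and each vertex of $U$ has at most $t/20$ non-neighbors in $Q$. Then $G$ has an $H$-minor.
\end{lemma}

\begin{proof}
By deleting vertices from $U$, we may assume that $k=t-|U|\ge0$. A \emph{gadget} is a $K_4$-minor of $G$ that meets $U$ in exactly three vertices, its \emph{roots}, which lie in different branch sets.

\begin{claim}
There are $k$ disjoint gadgets.
\end{claim}

\begin{subproof}
Take a maximal family of disjoint $4$-cliques, each with three vertices in $Q$ and one outside $U$. Let $J$ be their union. We may assume that there are fewer than $k$ of them. For $u\in Q\setminus J$, let $n(u)$ be its number of non-neighbors in $Q\setminus J$. Then $u$ has at least $t-1-(|U|-n(u))-(k-1)=n(u)$ neighbors outside $U\cup J$.

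For $x\notin U\cup J$, the set $N(x)\cap(Q\setminus J)$ contains no triangle. By the Caro--Wei bound, the sum of $1/n(u)$ over this set is at most $2$; in particular the set has at most $t/10$ vertices. Summing over $x$ shows that $Q\setminus J$ has at least $|Q\setminus J|/2>|X|$ neighbors outside $U\cup J$. Hence $C\setminus(U\cup J)$ is nonempty. It induces a graph with minimum degree at least $t/2$, which has a $\lfloor t/8\rfloor$-connected subgraph $L$.

By \eqref{eq:conn} and Menger's theorem, there are $3k$ disjoint paths from $U$ to $L$, meeting $U\cup V(L)$ only in their ends. Group their ends in $L$ into $k$ triples, and add a new vertex of $L$ to each triple. Choose three private neighbors in $L$ for each of these $4k$ vertices. Deleting the $4k$ vertices from $L$ leaves a $6k$-linked graph. So $L$ contains $k$ disjoint subdivisions of $K_4$ with the chosen quadruples as branch vertices. Together with the paths, they form $k$ disjoint gadgets.
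\end{subproof}

Choose vertices $h_1,\dots,h_k$ of $H$, and one more for each vertex of $U\cap X$ that is not a root, all of degree three and pairwise at distance at least four. Map the neighbors of $h_i$ to the roots of the $i$th gadget, and map the additional vertices to the corresponding vertices of $U\cap X$. Call the vertices mapped so far \emph{fixed}.

Extend this map to a bijection $\phi:V(H)\setminus\{h_1,\dots,h_k\}\to U$. Call an edge \emph{bad} if it has an unfixed end and is mapped to a non-edge, and choose $\phi$ with the fewest bad edges. We use the switching argument of Sauer and Spencer \cite{sauer}. Suppose that a bad edge has an unfixed end $a$. Unfixed vertices are mapped to $Q$. So all but at most $6t/20+4$ unfixed vertices $a'$ have the following properties: $a'$ is neither equal nor adjacent to $a$, $\phi(a')$ is adjacent to the images of all neighbors of $a$, and $\phi(a)$ is adjacent to the images of all neighbors of $a'$. Exchanging $\phi(a)$ and $\phi(a')$ reduces the number of bad edges, a contradiction.

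So there is no bad edge. Every edge of $H$ without an unfixed end lies within some $\{h_i\}\cup N(h_i)$. Using the branch sets of the gadgets for these vertices gives an $H$-minor.
\end{proof}

\subsection{Completing the proof}

We need an almost spanning blow-up lemma in which $\epsilon$ does not depend on the number of clusters. It follows from the dense case of the blow-up lemma of Allen, B\"ottcher, H\`an, Kohayakawa and Person \cite{abhkp} by padding with isolated vertices.

\begin{lemma}[\cite{abhkp}]\label{lem:blowup}
For all $d,\alpha>0$ there is $\epsilon>0$ such that the following holds for every graph $R$ and all sufficiently large $m$. Suppose that the vertices of $R$ are disjoint $m$-subsets of $V(G)$, and that every edge of $R$ is an $\epsilon$-regular pair of density at least $d$. If a graph with maximum degree at most six has a homomorphism to $R$ mapping at most $(1-\alpha)m$ vertices to each vertex of $R$, then it is a subgraph of $G$.
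\end{lemma}

We can now prove Theorem \ref{thm:main}, which we restate.

\mainthm*

\begin{proof}
Let $G$ have minimum degree at least $t-1$. First assume that $H$ is admissible, and suppose that $G$ has no $H$-minor. Choose $C$ and $X$ as above, and apply Lemma \ref{lem:local} with $\theta=\eta/10$.

Take $0<\epsilon\ll d\ll\eta/K'$. Apply the degree form of the regularity lemma \cite{ks} to $G[F_0\cup X]$, refining the partition given by $X$ and the sets $F_j$. Let $m$ be the size of the clusters and let $R$ be the reduced graph, whose order is bounded independently of $t$. Each vertex in a cluster loses at most $\eta t/10$ neighbors through deleted edges and exceptional vertices.

Let $V_j$ and $X_R$ be the sets of clusters inside $F_j$ and $X$. The hypotheses of Theorem \ref{thm:reduced} hold with $X_R$ in the role of $X$ and with $D=\lceil(1-\eta/5)t/m\rceil$. Note that $Dm\le t$.

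Suppose that outcome (a) holds. Each cluster lies in at most $t/((1+\eta/2)D)\le(1-\eta/4)m$ sets of the placement. For each edge of $H$, choose an edge of $R$ joining the sets of its ends. For each $h\in V(H)$, take a copy of a minimal tree within its set that contains the at most three vertices at which these edges attach. Connect these disjoint copies according to the chosen edges. The resulting graph has an $H$-minor and maximum degree at most six, and Lemma \ref{lem:blowup} embeds it in $G$. This is a contradiction.

So outcome (b) holds for some set $U_R$ of clusters. Let $Q$ be the union of the clusters of $U_R\setminus X_R$ with at most $\gamma D$ neighbors outside $U_R$. Let $U_1$ be the union of $Q$ and the clusters of $U_R\cap X_R$. Then $|U_1|\le(1+\beta)t$. Since $Q\subseteq F_1$, each vertex of $Q$ has at least $(1-3\gamma)t$ neighbors in $U_1$, and hence at most $4\gamma t$ non-neighbors there. Therefore at most $81\gamma t$ vertices of $U_1\cap X$ have more than $t/20$ non-neighbors in $Q$. Deleting them from $U_1$ gives a set to which Lemma \ref{lem:near} applies, again a contradiction.

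This proves the theorem for admissible graphs with at least $t_1$ vertices, for some $t_1$. Now let $H$ be any subcubic graph with $t\ge t_1^2$ vertices. By adding edges, we may assume that the vertices of degree less than three are pairwise adjacent, so there are at most three of them. Let $H_1$ be the union of the components other than $K_4$. If $|V(H_1)|\le\sqrt t$, then $H$ is admissible. Otherwise $H_1$ is admissible and has more than $t_1$ vertices.

Stiebitz \cite{stiebitz} proved that a graph with minimum degree at least $a+b+1$ splits into two parts with minimum degree at least $a$ and $b$. So $G$ has disjoint subgraphs consisting of one with minimum degree at least $|V(H_1)|-1$, and one with minimum degree at least three for each $K_4$ component of $H$. The first has an $H_1$-minor, and the others have $K_4$-minors by a theorem of Dirac \cite{dirac}. Hence $G$ has an $H$-minor, and so it contains a subdivision of $H$.
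\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Theorem \ref{thm:main} fails for maximum degree five. A subdivision of $K_6$ in a bipartite graph has at least $12$ vertices, because at least six edges of $K_6$ have both ends on the same side. So if $H$ is a disjoint union of copies of $K_6$ with $t$ vertices in total, then $K_{t-1,t-1}$ contains no subdivision of $H$.

\begin{question}
Does every sufficiently large graph with maximum degree four satisfy Question \ref{q:subdiv}?
\end{question}

Liu and Yoo \cite{liuyoo} remarked that they knew of no planar graph failing Question \ref{q:minor} or Question \ref{q:subdiv}. For subdivisions there is one, by the congruence that Grinberg \cite{grinberg} used to rule out Hamiltonian cycles.

\begin{proposition}
There is a planar graph on $25$ vertices with no subdivision in $K_{24,24}$.
\end{proposition}

\begin{proof}
Let $H$ be the dual of Grinberg's cubic graph on $46$ vertices. It is a triangulation on $25$ vertices, of which $21$ have degree five, three have degree eight and one has degree nine. A subdivision in $K_{24,24}$ partitions $V(H)$ into sets $A$ and $B$ according to the sides. An edge inside one set uses a subdividing vertex on the other side, so $|A|+e(B)\le24$ and $|B|+e(A)\le24$. Each of the $46$ faces has an edge inside $A$ or $B$, so $e(A)+e(B)\ge23$. Equality therefore holds throughout, and $e(A)=|A|-1$ and $e(B)=|B|-1$. It follows that
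\[
\sum_{v\in A}(\deg v-2)=e(A,B)-2=\sum_{v\in B}(\deg v-2).
\]
This is impossible, since exactly one of the $25$ terms is not divisible by three.
\end{proof}

This graph is not $3$-degenerate. We have not settled Diwan's conjecture \cite{diwan} on planar maximal $3$-degenerate graphs, or the conjecture of Liu and Yoo on apex-outerplanar graphs. Finally, our use of the regularity lemma makes $t_0$ very large, and it would be interesting to determine which small subcubic graphs fail Question \ref{q:minor}.

\begin{thebibliography}{99}
\small
\bibitem{akr} A. Agrawal, P. Klein and R. Ravi. When trees collide: an approximation algorithm for the generalized Steiner problem on networks. \emph{SIAM J. Comput.} 24 (1995).
\bibitem{abhkp} P. Allen, J. B\"ottcher, H. H\`an, Y. Kohayakawa and Y. Person. Blow-up lemmas for sparse graphs. \emph{Discrete Anal.} 2025:8.
\bibitem{dirac} G. A. Dirac. A property of 4-chromatic graphs and some remarks on critical graphs. \emph{J. London Math. Soc.} 27 (1952).
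\bibitem{diwan} A. A. Diwan. Subdivisions of maximal 3-degenerate graphs of order $d+1$ in graphs of minimum degree $d$. \emph{J. Graph Theory} (2021).
\bibitem{edwards} K. Edwards and G. Farr. Fragmentability of graphs. \emph{J. Combin. Theory Ser. B} 82 (2001).
\bibitem{grinberg} E. Ja. Grinberg. Plane homogeneous graphs of degree three without Hamiltonian circuits. \emph{Latvian Math. Yearbook} 4 (1968).
\bibitem{hkl} J. Haslegrave, J. Kim and H. Liu. Extremal density for sparse minors and subdivisions. arXiv:2012.02159.
\bibitem{hnw} K. Hendrey, S. Norin and D. R. Wood. Extremal functions for sparse minors. arXiv:2107.08658.
\bibitem{ks} J. Koml\'os and M. Simonovits. Szemer\'edi's regularity lemma and its applications in graph theory. In \emph{Combinatorics, Paul Erd\H{o}s is Eighty}, Vol.~2, 1996.
\bibitem{liuyoo} C.-H. Liu and Y. Yoo. Tight minimum degree conditions for apex-outerplanar minors and subdivisions in graphs and digraphs. arXiv:2403.11470.
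\bibitem{mader} W. Mader. Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte. \emph{Abh. Math. Sem. Univ. Hamburg} 37 (1972).
\bibitem{norin} S. Norin and J. Turcotte. Limits of degeneracy for colouring graphs with forbidden minors. \emph{Trans. Amer. Math. Soc.} (2025).
\bibitem{openai} OpenAI. A counterexample to Hadwiger's conjecture. Preprint, 2026.
\bibitem{prs} S. Plotkin, S. Rao and W. D. Smith. Shallow excluded minors and improved graph decompositions. In \emph{Proc. SODA}, 1994.
\bibitem{reedwood} B. Reed and D. R. Wood. Forcing a sparse minor. \emph{Combin. Probab. Comput.} 25 (2016).
\bibitem{sauer} N. Sauer and J. Spencer. Edge disjoint placement of graphs. \emph{J. Combin. Theory Ser. B} 25 (1978).
\bibitem{seymour2016} P. Seymour. Hadwiger's conjecture. In \emph{Open Problems in Mathematics}, Springer, 2016.
\bibitem{seymour2017} P. Seymour. Open problem, Banff International Research Station, 2017.
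\bibitem{speck} E. Speckenmeyer. On feedback vertex sets and nonseparating independent sets in cubic graphs. \emph{J. Graph Theory} 12 (1988).
\bibitem{stiebitz} M. Stiebitz. Decomposing graphs under degree constraints. \emph{J. Graph Theory} 23 (1996).
\bibitem{tw} R. Thomas and P. Wollan. An improved linear edge bound for graph linkages. \emph{European J. Combin.} 26 (2005).
\bibitem{turner} G. E. Turner. A generalization of Dirac's theorem: subdivisions of wheels. \emph{Discrete Math.} 297 (2005).
\end{thebibliography}

\end{document}
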